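\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{itheo}{Theorem}
\newtheorem{icoro}[itheo]{Corollary}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{coro}[defi]{Corollary}

\newcommand{\rem}{\paragraph{Remark:}}
\newcommand{\nota}{\paragraph{Notation:}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\Prob}{\mathbf P}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Separation profiles and asymptotic cones\\ of groups satisfying a law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated group which satisfies a law and is not virtually nilpotent, for instance an infinite Burnside group.
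We prove that its separation profile is at least $n^{1-o(1)}$, and at least a constant multiple of $n/\log n$ if $G$ has exponential growth.
We also show that no closed separable subset disconnects an asymptotic cone of $G$, even locally.
\end{abstract}

\tableofcontents

\section*{Introduction}

\paragraph{}
A group $G$ \emph{satisfies a law} if there is a non-trivial reduced word $w$ which takes the value $1$ whenever its variables are replaced by elements of $G$.
Solvable groups and groups of finite exponent are the main examples.
The latter include the free Burnside groups $\mathbf B_m(q)$ of rank $m\geq 2$ and odd exponent $q \geq 665$.
S.I.~Adian proved that these grow exponentially \cite{Adi79} and are not amenable \cite{Adi82}.
Although a law is an algebraic condition, it has geometric consequences.
C.~Dru\c tu and M.~Sapir showed that if a finitely generated group satisfies a law and is not virtually cyclic, then its asymptotic cones have no cut point \cite{DS05}.
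In the Cayley graph, this means that one can go around any single ball at a linear cost \cite{DMS10}.
It says little about the number of obstacles which can be avoided at the same time.

\paragraph{}
A standard way to measure this was introduced by I.~Benjamini, O.~Schramm and \'A.~Tim\'ar \cite{BST12}.
Given a finite graph $\Gamma$, let $\cut(\Gamma)$ be the least number of vertices whose removal leaves only components with at most half of the vertices of $\Gamma$.
The \emph{separation profile} of a finitely generated group $G$ is
\[
	\sep_G(n) = \max\left\{ \cut(\Gamma) \mid \Gamma \text{ is a subgraph of the Cayley graph with at most } n \text{ vertices}\right\}.
\]
Up to constants it does not depend on the generating set.
It is monotone under \emph{regular maps}, i.e.\ Lipschitz maps whose fibers have bounded cardinality.
In particular it is monotone under coarse embeddings.

\paragraph{}
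The profile of a group with polynomial growth of degree $d\geq 1$ is of order $n^{1-1/d}$ \cite{HMT20}.
D.~Hume, J.M.~Mackay and R.~Tessera discovered a dichotomy for connected unimodular Lie groups: the profile is either $O(n^{1-\epsilon})$ for some $\epsilon>0$, or of order at least $n/\log n$ \cite{HMT22}.
Among discrete groups satisfying a law, the following is known.
C.~Le~Coz and A.~Gournay proved that the profile of a solvable group of exponential growth is not $O(n^{1-\epsilon})$ for any $\epsilon>0$ \cite{LG19}.
Later they obtained the lower bound $n/\log n$ for metabelian groups of exponential growth, by constructing a regular map from the lamplighter group \cite{GL24}.
The first argument relies on F\o lner sets and the second one on the structure of metabelian groups.
Neither applies to free Burnside groups, for which we are not aware of any polynomial lower bound.

\paragraph{}
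This raises the following problem.
Which groups satisfying a law have a separation profile in $O(n^{1-\epsilon})$ for some $\epsilon >0$, and do the other ones reach the threshold $n/\log n$?
Our main theorem answers the first question completely, and the second one for all groups of exponential growth.

\begin{itheo}
\label{res: main - separation}
	Let $G$ be a finitely generated group satisfying a law.
	\begin{enumerate}
		\item If $G$ has exponential growth, then there is $c>0$ such that for every $n \geq 2$,
		\[
			\sep_G(n) \geq \frac{cn}{\log n}.
		\]
		\item If $G$ is not virtually nilpotent, then for every $\epsilon>0$ and every sufficiently large $n$, we have $\sep_G(n) \geq n^{1-\epsilon}$.
	\end{enumerate}
\end{itheo}

The first bound is optimal, since the profiles of the lamplighter group and of $BS(1,2)$ are of order $n/\log n$ \cite{HMT22}.
It applies to the free Burnside groups above.
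It also applies to the quotient $H/H^q$ of a non-elementary torsion-free hyperbolic group $H$ for large odd $q$, which has exponential growth by a theorem of R.~Coulon \cite{Cou12}.
We do not prove a matching upper bound for these periodic groups.
The second bound holds for every infinite finitely generated group of finite exponent.

\paragraph{}
D.~Hume and A.~Sisto deduced from \cite{DS05} that a group of exponential growth satisfying a law does not coarsely embed in a hyperbolic group \cite{HS17}.
The product $\mathbf H^a \times \mathbf R^b$ of a real hyperbolic space and a Euclidean space has a profile in $O(n^{1-\epsilon})$ for some $\epsilon>0$ \cite{HMT22}.
Hence Theorem~\ref{res: main - separation} gives the following extension of their result.

\begin{icoro}
	A finitely generated group which satisfies a law and admits a regular map to $\mathbf H^a \times \mathbf R^b$ is virtually nilpotent.
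\end{icoro}

Theorem~\ref{res: main - separation} is proved by drawing large graphs economically in the Cayley graph.
The same construction provides fat minors in the sense of A.~Georgakopoulos and P.~Papasoglu \cite{GP23} (see Definition~\ref{def: fat minor}).
We write $K_N$ for the complete graph on $N$ vertices.

\begin{itheo}
\label{res: main - minors}
	Let $G$ be a finitely generated group which satisfies a law and is not virtually nilpotent.
	For all $N$ and $r$, its Cayley graph contains $K_N$ as an $r$-fat minor.
	If $G$ has exponential growth, then there is $C>0$ such that for every $N\geq 3$ one can find $K_N$ as a $(\log N)$-fat minor inside a ball of radius $C \log N$.
\end{itheo}

Georgakopoulos and Papasoglu conjectured that a finitely generated group which excludes some fat minor is virtually planar.
J.~MacManus proved it for finitely presented groups \cite{Mac24}, hence for virtually nilpotent ones.
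Thus the conjecture holds for all groups satisfying a law.
Finally we strengthen the theorem of Dru\c tu and Sapir, replacing a point by an arbitrary closed separable subset.

\begin{itheo}
\label{res: main - cones}
	Let $G$ be a finitely generated group which satisfies a law and is not virtually nilpotent.
	There is $C>0$, depending only on the law, with the following property.
	Let $Z$ be a closed separable subset of an asymptotic cone of $G$.
	Any two distinct points $x$ and $y$ of this cone are joined by a path of length at most $C|x-y|$ which meets $Z$ at most at its endpoints.
\end{itheo}

In particular these cones have no local cut point, and every finite graph embeds topologically in them.
None of this follows formally from the absence of cut points.
Indeed the product $\mathbf F_2 \times \mathbf Z$ has exponential growth and its cones have no cut point.
Yet it coarsely embeds in $\mathbf H^2 \times \mathbf R$, and its cones are disconnected by lines.
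So the law has to be used again, in a quantitative way.
All our results follow from a single statement, whose precise form is Theorem~\ref{res: detours}.

\paragraph{Main fact.}
Assume that $G$ satisfies a law, and let $V(\ell)$ be the cardinality of a ball of radius $\ell$.
Any two points $x$ and $y$ are joined by a random path of length $O(D)$, where $D=\ell+|x-y|$, with the following property.
A given vertex at distance more than $\ell+1$ from $x$ and $y$ is visited with probability $O(DV(\ell)^{-\delta})$.
The exponent $\delta>0$ only depends on the law.

\paragraph{}
Let us explain the idea for the law $t^q$.
Put $s = x^{-1}y$ and choose $a$ and $b$ at random in the ball of radius $\ell$.
The relation $(asb)^q=1$ gives a loop in the Cayley graph.
If we erase one occurrence of $s$ and translate what remains, we get a path from $x$ to $y$.
However there is no reason for this path to be well distributed.
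The same elements $a$ and $b$ are used over and over, and nothing is known about the distribution of $(asb)^2$.
The path could very well return to a fixed vertex with large probability.

\paragraph{}
Instead of excluding this situation we take advantage of it.
If some vertex is visited too often, then a proper arc of the loop represents a fixed element of $G$ with non-negligible probability.
We condition on this event and close the arc by a deterministic path.
This produces a new loop with fewer random pieces, to which the same argument applies.
The process cannot go on until the end, because in a short arc each random element occurs only once.
The loop at which it stops provides the desired path (see Section~\ref{sec: detours}).

\paragraph{}
In Section~\ref{sec: complete graphs} we use these paths to connect randomly chosen points, and we prove Theorem~\ref{res: main - minors}.
Theorem~\ref{res: main - separation} is obtained by keeping only the paths indexed by the edges of an expander (see Section~\ref{sec: separation}).
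Asymptotic cones are studied in Section~\ref{sec: cones}.

\section{Growth and laws}
\label{sec: preliminaries}

\paragraph{}
Throughout the article $G$ is a group with a fixed finite generating set, and $X$ is the corresponding Cayley graph.
We write $|g|$ for the word length of $g\in G$ and $|g-h| = |g^{-1}h|$ for the distance between two vertices.
This distance is invariant under left translations.
The set of vertices at distance at most $r$ from $g$ is denoted by $B(g,r)$.
We put $B(r) = B(1,r)$ and $V(r) = |B(r)|$, so that $B(g,r) = gB(r)$.

\paragraph{}
A \emph{path} in $X$ is a finite sequence of vertices in which consecutive terms are equal or adjacent.
Its \emph{length} is its number of steps.
For every $g \in G$ we choose a geodesic $\sigma_g$ from $1$ to $g$.

\paragraph{}
The function $V$ satisfies $V(r+r') \leq V(r)V(r')$ for all integers $r,r' \geq 0$.
Hence, if $G$ has exponential growth, there is $\lambda>1$ such that $\lambda^r \leq V(r) \leq V(1)^r$ for every integer $r \geq 0$.
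For the other groups we use the following form of Gromov's theorem.

\begin{theo}[Breuillard--Green--Tao {\cite[Corollary 11.2]{BGT12}}]
\label{res: doubling}
	For every $K\geq 1$ there is $r_0$ with the following property.
	If $V(2r) \leq KV(r)$ for some integer $r \geq r_0$, then $G$ is virtually nilpotent.
\end{theo}

Thus if $G$ is not virtually nilpotent, $V(2r)/V(r)$ tends to infinity.
In particular, for every $d$ we have $V(r) \geq r^d$ provided $r$ is large enough.

\begin{lemm}
\label{res: normal form}
	Assume that $G$ satisfies a law $w$.
	Then it satisfies a law $y_1y_2\cdots y_k$ of length $k = 2|w|$, where each $y_i$ is a variable or the inverse of a variable, and where $y_i$ and $y_{i+1}$ involve distinct variables for every $i<k$.
\end{lemm}

\begin{proof}
	Replace in $w$ each variable $t$ by a product $t't''$ of two new variables.
	The resulting word is still a law of $G$.
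	Two consecutive letters of this word involve the same variable only if they come from a subword $tt^{-1}$ or $t^{-1}t$ of $w$.
	This does not happen, since $w$ is reduced.
\end{proof}

\nota
From now on we assume that $G$ satisfies a law $y_1\cdots y_k$ as in Lemma~\ref{res: normal form}.
The letter $k$ always stands for its length.
Note that $k \geq 2$.

\section{Random detours}
\label{sec: detours}

This section is devoted to the following statement.
By a \emph{random path} we mean a finitely supported probability measure on the set of paths of $X$.

\begin{theo}
\label{res: detours}
	Let $r$ and $\ell$ be integers with $1 \leq r \leq \ell$.
	Let $x,y \in G$ and put $D = \ell + |x-y|$.
	There exists a random path $\eta$ from $x$ to $y$, of length at most $30k^2D$, with the following property.
	For every $z \in G$ such that $|z-x| > \ell+r$ and $|z-y| > \ell + r$,
	\[
		\Prob\bigl(\eta \text{ meets } B(z,r)\bigr) \leq 60k^2\, \frac Dr \left( \frac{V(4kr)}{V(\ell)}\right)^{1/2k}.
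	\]
\end{theo}

\paragraph{}
We put $s = x^{-1}y$ and
\[
	\theta = \left( \frac{2V(4kr)}{V(\ell)}\right)^{1/2k}.
\]
It is enough to bound the probability by $30k^2\theta D/r$.
If $\theta >1$, a geodesic will do, so we assume that $\theta \leq 1$.
The statement is invariant under left translations and under exchanging $x$ and $y$.
Consequently it suffices to prove it for one of the two pairs $(1,s)$ and $(1,s^{-1})$.

\subsection{The loop associated to the law}

\paragraph{}
For each variable $t$ of the law we choose two elements $a_t$ and $b_t$ uniformly in $B(\ell)$, all these choices being independent.
We extend $\sigma_{a_t}$ and $\sigma_{b_t}$ to paths of length exactly $\ell$ by repeating their last vertex.
Concatenating translates of $\sigma_{a_t}$, $\sigma_s$ and $\sigma_{b_t}$, we obtain a path of length $2\ell+|s|$ from $1$ to $a_tsb_t$.
We associate this path to the letter $t$, and the reversed path to the letter $t^{-1}$.

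\paragraph{}
We now concatenate translates of the paths associated to $y_1, \dots, y_k$, starting at $1$.
This defines a random path
\[
	\gamma \colon \{0,1,\dots,T\} \to G, \quad \text{where} \quad T = k(2\ell+|s|) \leq 2kD.
\]
Since $y_1\cdots y_k$ is a law of $G$, we always have $\gamma(T) = \gamma(0) = 1$.

\paragraph{}
The time interval $[0,T]$ is divided into $k$ intervals, one for each letter, that we call \emph{blocks}.
Each block consists of an interval of length $\ell$, an interval of length $|s|$ and another interval of length $\ell$.
We call the middle one its \emph{bridge} and the other two its \emph{legs}.
There are $2k$ legs.
This subdivision is deterministic.
Along a bridge the increments $\gamma(i)^{-1}\gamma(i+1)$ are deterministic as well, and their product is $s^{\pm1}$.
Each leg is governed by one element $a_t$ or $b_t$: the increments along the leg only depend on this element, and their product is this element or its inverse.
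By our choice of the law, the four legs of two consecutive blocks are governed by four independent elements.

\subsection{Concentrated intervals}

\begin{defi}
\label{def: concentrated}
	Let $j \geq 0$ be an integer.
	An interval $[p,p'] \subset [0,T]$ with integer endpoints is \emph{$j$-concentrated} if the following holds.
	\begin{enumerate}
		\item It contains at least one leg and at most $2k-j$ legs.
		\item There are $u,u' \in G$, each of length at most $6kjD$, such that
		\[
			\Prob\left( \gamma(p)^{-1}\gamma(p') \in uB(2jr)u' \right) \geq \theta^j.
		\]
	\end{enumerate}
\end{defi}

\rem
The interval $[0,T]$ is $0$-concentrated, with $u=u'=1$.
This is the only place where the equality $\gamma(T)=1$ is used.
On the other hand, the first condition forces $j \leq 2k-1$.

\begin{lemm}
\label{res: contains block}
	Every $j$-concentrated interval contains a block.
\end{lemm}

\begin{proof}
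	Suppose that $[p,p']$ is $j$-concentrated and contains no block.
	Then it lies in the union of two consecutive blocks.
	Choose a leg contained in $[p,p']$, and let $c$ be the element $a_t$ or $b_t$ which governs it.
	No other leg of these two blocks is governed by $c$.
	Let us fix the values of all the random elements except $c$.
	Then $\gamma(p)^{-1}\gamma(p') = hc^{\pm 1}h'$, where $h$ and $h'$ do not depend on $c$.
	Since $c$ is uniformly distributed in $B(\ell)$, we get for all $u,u' \in G$,
	\[
		\Prob\left( \gamma(p)^{-1}\gamma(p') \in uB(2jr)u' \right) \leq \frac{V(2jr)}{V(\ell)} \leq \frac{V(4kr)}{V(\ell)} < \theta^{2k} \leq \theta^j.
	\]
	This contradicts the second condition of the definition.
\end{proof}

\subsection{Construction of the detour}

\begin{proof}[Proof of Theorem~\ref{res: detours}]
	Let $j$ be the largest integer for which there exists a $j$-concentrated interval.
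	Let $[p,p']$ be such an interval, and let $u$ and $u'$ be given by Definition~\ref{def: concentrated}.
	We denote by $E$ the event
	\[
		\gamma(p)^{-1}\gamma(p') \in uB(2jr)u'.
	\]
	Its probability is at least $\theta^j$.
	By Lemma~\ref{res: contains block} the interval $[p,p']$ contains a block.
	We write $[m,m']$ for its bridge, so that its legs are $[m-\ell,m]$ and $[m',m'+\ell]$.
	The element $s' = \gamma(m)^{-1}\gamma(m')$ is deterministic and equals $s$ or $s^{-1}$.

	\paragraph{}
	We define two random paths $\alpha$ and $\alpha'$.
	\begin{itemize}
		\item The path $\alpha$ runs backward along $\gamma$ from time $m-\ell$ to time $p$, and then follows $\gamma(p)\sigma_u$. It ends at $\gamma(p)u$.
		\item The path $\alpha'$ runs forward along $\gamma$ from time $m'+\ell$ to time $p'$, and then follows $\gamma(p')\sigma_{u'^{-1}}$. It ends at $\gamma(p')u'^{-1}$.
	\end{itemize}
	When $E$ occurs, the terminal points of $\alpha$ and $\alpha'$ are at distance at most $2jr$.
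	We join them by a geodesic $\tau$.
	We then go from $\gamma(m)$ to $\gamma(m')$ by following successively the leg $[m-\ell,m]$ backward, $\alpha$, $\tau$, the reverse of $\alpha'$, and the leg $[m',m'+\ell]$ backward.
	Translating this path by $\gamma(m)^{-1}$, we get a path $\eta$ from $1$ to $s'$.
	We endow it with the conditional probability $\Prob(\,\cdot \mid E)$.
	Since $j \leq 2k$ and $r \leq D$, its length is at most
	\[
		T + 12kjD + 2jr \leq 2kD + 24k^2D + 4kD \leq 30k^2D.
	\]

	\paragraph{}
	The lengths of $\alpha$ and $\alpha'$ are deterministic and at most $T+6kjD \leq 14k^2D$.
	On each of these two paths we mark the points visited at the times $0, r, 2r, \dots$, and we translate them by $\gamma(m)^{-1}$.
	In this way we obtain at most $2(14k^2D/r+1) \leq 30k^2D/r$ random points of $\eta$, that we call \emph{marks}.
	Each mark has one of the two forms
	\begin{align}
		&\gamma(m)^{-1}\gamma(i)c, && \text{with } p \leq i \leq m-\ell, \label{eqn: first form}\\
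		&s'\gamma(m')^{-1}\gamma(i)c, && \text{with } m'+\ell \leq i \leq p', \label{eqn: second form}
	\end{align}
	where $i$ and $c$ are deterministic and $|c| \leq 6kjD$.
	Let $z \in G$ be at distance more than $\ell+r$ from both $1$ and $s'$.
	We put $\rho = 2(j+1)r$.
	Note that $\rho \leq 4kr \leq 4kD$.

	\paragraph{Claim 1:} If $\eta$ meets $B(z,r)$, then some mark belongs to $B(z,\rho)$.
	The two legs of the block contribute to $\eta$ two subpaths, contained in $B(1,\ell)$ and $B(s',\ell)$ respectively.
	They do not meet $B(z,r)$.
	Every point of $\eta$ which comes from $\alpha$ or $\alpha'$ is at distance at most $r$ from a mark.
	Every point which comes from $\tau$ is at distance at most $2jr+r$ from a mark.
	The claim follows from the triangle inequality.

	\paragraph{Claim 2:} Conditionally on $E$, each mark belongs to $B(z,\rho)$ with probability less than $\theta$.
	Assume that this fails for some mark.
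	Then the unconditional probability that this mark belongs to $zB(\rho)$ is at least $\theta\Prob(E) \geq \theta^{j+1}$.
	We show that there is a $(j+1)$-concentrated interval.

	Suppose first that the mark has the form~(\ref{eqn: first form}).
	With probability at least $\theta^{j+1}$ we have
	\[
		\gamma(i)^{-1}\gamma(m) \in cB(\rho)z^{-1}.
	\]
	As this event is not empty, $|z| \leq T + |c| + \rho \leq 6k(j+1)D$.
	The interval $[i,m]$ lies in $[p,p']$.
	It contains the leg $[m-\ell,m]$ but not the leg $[m',m'+\ell]$.
	Hence it contains at least one and at most $2k-j-1$ legs.
	Thus it is $(j+1)$-concentrated.

	Suppose now that the mark has the form~(\ref{eqn: second form}).
	With probability at least $\theta^{j+1}$ we have
	\[
		\gamma(m')^{-1}\gamma(i) \in \left(s'^{-1}z\right)B(\rho)c^{-1}.
	\]
	As before $|s'^{-1}z| \leq T + |c| + \rho \leq 6k(j+1)D$.
	The interval $[m',i]$ lies in $[p,p']$ and contains the leg $[m',m'+\ell]$ but not the leg $[m-\ell,m]$.
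	So it is $(j+1)$-concentrated.
	In both cases we contradict the maximality of $j$.

	\paragraph{}
	By Claims 1 and 2, the path $\eta$ meets $B(z,r)$ with probability at most $30k^2\theta D/r$.
	Since $\eta$ was defined independently of $z$, this proves the theorem for the pair $(1,s')$.
\end{proof}

\section{Drawing complete graphs}
\label{sec: complete graphs}

\paragraph{}
We now connect many points simultaneously.
The vertices are placed uniformly at random in a ball, as in the wirings of O.~Kalifa for groups of polynomial growth \cite{Kal24}.
The edges are provided by Theorem~\ref{res: detours}.

\nota
We put $\kappa = 224k$.
An \emph{edge} of $K_N$ is a two-element subset of $\{1,\dots,N\}$.

\begin{prop}
\label{res: drawing}
	Let $N \geq 3$, $r\geq 1$ and $L \geq 1$ be integers such that
	\begin{equation}
	\label{eqn: hypothesis}
		V(L) \geq \bigl(\kappa N L V(r)\bigr)^\kappa.
	\end{equation}
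	There exist an integer $\ell$ with $r \leq \ell \leq L$, points $x_1,\dots,x_N \in B(L)$, and for every edge $e = \{i,j\}$ of $K_N$ a path $\eta_e$ between $x_i$ and $x_j$, with the following properties.
	\begin{enumerate}
		\item \label{enu: length} The length of $\eta_e$ is at most $90k^2L$.
		\item \label{enu: far} If $h \notin e$, then $\eta_e$ does not meet $B(x_h,7\ell)$.
		\item \label{enu: disjoint} If $e \neq e'$, then every vertex of $\eta_{e'}$ at distance at most $r$ from $\eta_e$ belongs to $B(x_h,2\ell)$ for some $h \in e \cap e'$.
	\end{enumerate}
\end{prop}

\rem
It follows from \ref{enu: far} that $|x_i-x_h| > 7\ell$ whenever $i \neq h$.
Indeed $x_i$ lies on $\eta_{\{i,j\}}$, where $j$ is any third index.

\begin{proof}
	We write $Q = \kappa NLV(r)$.
	Let $\ell$ be the largest integer such that $V(\ell) \leq V(L)^{1/14}$.
	Since $V(r) \leq Q \leq V(L)^{1/14} < V(L)$, we have $r \leq \ell < L$.
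	By submultiplicativity,
	\[
		V(7\ell) \leq V(L)^{1/2} \quad \text{and} \quad V(\ell)^2 \geq V(\ell+1) > V(L)^{1/14}.
	\]
	In particular $V(\ell) \geq Q^{8k}$.
	As $V(4kr) \leq V(r)^{4k}$, we get
	\begin{equation}
	\label{eqn: ratios}
		\frac{V(7\ell)}{V(L)} \leq (\kappa NL)^{-3} \quad \text{and} \quad \left(\frac{V(4kr)}{V(\ell)}\right)^{1/2k} \leq (\kappa NL)^{-4}.
	\end{equation}

	\paragraph{}
	For every pair of points of $B(L)$ we fix a random path between them, given by Theorem~\ref{res: detours} with parameters $r$ and $\ell$.
	Here $D \leq 3L$.
	Hence these paths have length at most $90k^2L$, and they have at most $91k^2L$ vertices.
	We choose $x_1,\dots,x_N$ independently and uniformly in $B(L)$.
	Given these points, we sample the paths $\eta_e$ independently.
	Property \ref{enu: length} always holds.

	\paragraph{}
	Let $e$ be an edge and $h \notin e$.
	The point $x_h$ is independent of $\eta_e$.
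	So it lies at distance at most $7\ell$ from $\eta_e$ with probability at most $91k^2L\,V(7\ell)/V(L)$.
	By~(\ref{eqn: ratios}), the probability that \ref{enu: far} fails is at most
	\[
		N^3 \cdot 91k^2L \cdot (\kappa NL)^{-3} < \frac 12.
	\]

	\paragraph{}
	Let $e = \{i,j\}$ and $e'$ be distinct edges.
	We say that $(e,e')$ is \emph{bad} if $\eta_e$ meets $B(z,r)$ for some vertex $z$ of $\eta_{e'}$ lying outside $B(x_i,2\ell) \cup B(x_j,2\ell)$.
	Let us condition on $x_1,\dots,x_N$ and $\eta_{e'}$.
	Since $\ell + r \leq 2\ell$, Theorem~\ref{res: detours} applies to each such vertex $z$.
	By~(\ref{eqn: ratios}), the probability that there is a bad pair is at most
	\[
		N^4 \cdot 91k^2L \cdot 180k^2L \cdot (\kappa NL)^{-4} < \frac 12.
	\]

	\paragraph{}
	Consequently there is an outcome which satisfies \ref{enu: far} and has no bad pair.
	Consider for this outcome a vertex $z$ of $\eta_{e'}$ at distance at most $r$ from $\eta_e$, where $e \neq e'$.
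	Since $(e,e')$ is not bad, $z$ belongs to $B(x_h,2\ell)$ for some $h \in e$.
	Property \ref{enu: far} applied to $e'$ shows that $h \in e'$.
	This proves \ref{enu: disjoint}.
\end{proof}

The next lemma tells us when the assumption~(\ref{eqn: hypothesis}) is satisfied.

\begin{lemm}
\label{res: parameters}
	\leavevmode
	\begin{enumerate}
		\item If $G$ has exponential growth, there is $C_1>0$ such that~(\ref{eqn: hypothesis}) holds for every $N \geq 3$ with $r = \lceil \log N \rceil$ and $L = \lceil C_1\log N \rceil$.
		\item Assume that $G$ is not virtually nilpotent. Let $r \geq 1$ and $\epsilon >0$. Then~(\ref{eqn: hypothesis}) holds for every sufficiently large $N$ with $L = \lceil N^\epsilon \rceil$.
	\end{enumerate}
\end{lemm}

\begin{proof}
	In the first case $\log V(L) \geq L\log \lambda$ for some $\lambda>1$.
	The logarithm of the right-hand side of~(\ref{eqn: hypothesis}) is at most
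	\[
		\kappa\bigl(\log \kappa + \log N + \log L + 2\log N \log V(1)\bigr).
	\]
	This is less than $L \log \lambda$ for all $N \geq 3$, provided $C_1$ is large enough.
	In the second case the right-hand side of~(\ref{eqn: hypothesis}) is bounded above by a polynomial in $L$.
	By Theorem~\ref{res: doubling}, $V(L)$ eventually exceeds any polynomial.
\end{proof}

\begin{defi}
\label{def: fat minor}
	We say that $X$ contains $K_N$ as an \emph{$r$-fat minor} if there are connected subgraphs $B_1,\dots,B_N$ and, for every edge $e=\{i,j\}$, a path $P_e$ which joins $B_i$ to $B_j$ and has no interior vertex in $B_i \cup B_j$, with the following property.
	Any two of these subgraphs and paths are at distance at least $r$, except for the pairs $(B_i,P_e)$ with $i \in e$.
\end{defi}

\begin{proof}[Proof of Theorem~\ref{res: main - minors}]
	In view of Lemma~\ref{res: parameters}, it suffices to show that if~(\ref{eqn: hypothesis}) holds, then $K_N$ is an $r$-fat minor inside the ball of radius $91k^2L$.
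	(A fat $K_N$ contains a fat $K_{N'}$ for all $N' \leq N$.)
	We apply Proposition~\ref{res: drawing} and take for $B_i$ the subgraph spanned by $B(x_i,2\ell+1)$.
	Two of these subgraphs are at distance more than $3\ell-2 \geq r$.

	For $e = \{i,j\}$, let $P_e$ be a shortest subpath of $\eta_e$ joining $B_i$ to $B_j$.
	Its interior vertices lie outside $B_i\cup B_j$, and its endpoints are at distance exactly $2\ell+1$ from $x_i$ and $x_j$ respectively.
	Thus $P_e$ avoids $B(x_i,2\ell)$ and $B(x_j,2\ell)$.
	By \ref{enu: disjoint}, two distinct paths $P_e$ and $P_{e'}$ are at distance more than $r$.
	By \ref{enu: far}, if $h \notin e$, then $P_e$ and $B_h$ are at distance more than $5\ell-1 \geq r$.
	Finally, all these sets lie in the ball of radius $91k^2L$ by \ref{enu: length}.
\end{proof}

\rem
The radius in Theorem~\ref{res: main - minors} is optimal up to a constant, since a ball containing $N$ vertices has radius at least $\log N/\log V(1)$.

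\section{Separation profile}
\label{sec: separation}

\paragraph{}
Wirings of finite graphs were related to separation profiles by B.~Barrett and D.~Hume, who constructed wirings of volume $O(N\log N)$ in the lamplighter group \cite{BH21}.
We follow the same principle, and give the short argument needed in our setting.
It uses the existence of cubic expanders.

\begin{theo}[see Bollob\'as {\cite{Bol88}}]
\label{res: expanders}
	There is $\beta \in (0,1]$ such that for every even integer $N \geq 4$ there exists a $3$-regular graph $\Theta$ on $N$ vertices with the following property.
	Every set $U$ of at most $N/2$ vertices is joined to its complement by at least $\beta|U|$ edges.
\end{theo}

\begin{prop}
\label{res: lower bound}
	Let $N \geq 4$ be an even integer, and let $r,L\geq 1$ be integers satisfying~(\ref{eqn: hypothesis}).
	Then
	\[
		\sep_G\left(140k^2NL\right) \geq \frac{\beta Nr}{4000k^2L}.
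	\]
\end{prop}

\begin{proof}
	We apply Proposition~\ref{res: drawing} and view the graph $\Theta$ of Theorem~\ref{res: expanders} as a subgraph of $K_N$.
	Let $\Gamma$ be the union of the paths $\eta_e$, where $e$ runs over the $3N/2$ edges of $\Theta$.
	Each of them has at most $M = 91k^2L$ vertices.
	Hence the number $|\Gamma|$ of vertices of $\Gamma$ is at most $140k^2NL$.
	The balls $B(x_i,2\ell)$ are pairwise disjoint.
	Each of them contains at least $\ell \geq r$ vertices of $\Gamma$, since some path starts at its center and leaves it.
	Thus $|\Gamma| \geq Nr$.

	\paragraph{}
	Every vertex of $\Gamma$ lies on at most three of our paths.
	Indeed, if it lies on two of them, then by \ref{enu: disjoint} it belongs to some ball $B(x_h,2\ell)$.
	By \ref{enu: far}, all the paths through this vertex are then indexed by edges containing $h$.

	\paragraph{}
	Let $Z$ be a set of vertices of $\Gamma$ such that $|Z| < \beta Nr/(42M)$.
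	We delete from $\Theta$ the edges $e$ for which $\eta_e$ meets $Z$.
	There are at most $3|Z|$ of them.
	A component of the resulting graph with at most $N/2$ vertices is joined to its complement by deleted edges only.
	As each deleted edge has two endpoints, these small components contain altogether at most $6|Z|/\beta$ vertices.
	This number is less than $N$, because $r \leq M$.
	Hence there is a unique component $\Theta'$ with more than $N/2$ vertices, and it misses at most $6|Z|/\beta$ vertices of $\Theta$.
	Therefore it misses at most $3|Z| + 18|Z|/\beta \leq 21|Z|/\beta$ edges.

	\paragraph{}
	The paths indexed by the edges of $\Theta'$ form a connected subgraph of $\Gamma \setminus Z$.
	The number of vertices of $\Gamma$ outside this subgraph is at most
	\[
		\frac{21|Z|}\beta M < \frac{Nr}2 \leq \frac{|\Gamma|}2.
	\]
	So $\Gamma \setminus Z$ has a component with more than half of the vertices of $\Gamma$.
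	We conclude that $\cut(\Gamma) \geq \beta Nr/(42M)$, which gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{res: main - separation}]
	Assume first that $G$ has exponential growth.
	We choose $r$ and $L$ as in the first part of Lemma~\ref{res: parameters}.
	Then $r/L$ is bounded away from zero.
	By Proposition~\ref{res: lower bound}, there are $C_2,c_2>0$ such that for every even $N \geq 4$,
	\[
		\sep_G\left(\lceil C_2N\log N\rceil\right) \geq c_2N.
	\]
	Given a large integer $n$, let $N$ be the largest even integer with $C_2N\log N \leq n$.
	It is at least a constant multiple of $n/\log n$.
	Since $\sep_G$ is non-decreasing, we get the first assertion for large $n$.
	As $\sep_G(n) \geq 1$ for $n \geq 2$, it holds for all $n \geq 2$ after decreasing the constant.

	\paragraph{}
	Assume now that $G$ is not virtually nilpotent, and let $\epsilon \in (0,1)$.
	We use the second part of Lemma~\ref{res: parameters} with $r=1$ and $L = \lceil N^\epsilon\rceil$.
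	Proposition~\ref{res: lower bound} provides $C_3,c_3>0$ such that for every sufficiently large even $N$,
	\[
		\sep_G\left(\lceil C_3N^{1+\epsilon}\rceil\right) \geq c_3N^{1-\epsilon}.
	\]
	Since $(1-\epsilon)/(1+\epsilon) > 1-2\epsilon$, it follows that $\sep_G(n) \geq n^{1-2\epsilon}$ for every sufficiently large $n$.
	As $\epsilon$ is arbitrary, the second assertion is proved.
\end{proof}

\section{Asymptotic cones}
\label{sec: cones}

\paragraph{}
In this section $G$ is not virtually nilpotent.
We fix a non-principal ultrafilter $\omega$ on $\mathbf N$ and a sequence $(d_n)$ of positive numbers with $\lim_\omega d_n = \infty$.
The asymptotic cone $X_\omega$ consists of the sequences $(x_n)$ in $G$ such that $\lim_\omega |x_n|/d_n$ is finite.
It is endowed with the distance $\lim_\omega |x_n-y_n|/d_n$, sequences at distance zero being identified.
It is a geodesic space.
We write $\lim_\omega x_n$ for the point represented by $(x_n)$.
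A property holds \emph{$\omega$-almost surely} if the set of integers $n$ which satisfy it belongs to $\omega$.

\begin{lemm}
\label{res: empty interior}
	Every separable subset of $X_\omega$ has empty interior.
\end{lemm}

\begin{proof}
	Let $x = \lim_\omega x_n$ and $t>0$.
	Put $r_n = \lceil td_n \rceil$.
	Let $P_n$ be a maximal subset of $B(x_n,2r_n)$ whose points are at mutual distance more than $r_n$.
	By maximality $|P_n| \geq V(2r_n)/V(r_n)$.
	Hence $\lim_\omega |P_n| = \infty$ by Theorem~\ref{res: doubling}.
	The ultraproduct of the sets $P_n$ is therefore uncountable.
	It provides uncountably many points of the closed ball of center $x$ and radius $2t$, at mutual distance at least $t$.
	So no ball of $X_\omega$ is separable.
\end{proof}

\begin{prop}
\label{res: avoid separable}
	Let $Z$ be a closed separable subset of $X_\omega$.
	Any two points $x,y \in X_\omega \setminus Z$ are joined in $X_\omega \setminus Z$ by a path of length at most $60k^2|x-y|$.
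\end{prop}

\begin{proof}
	We can assume that $Z$ is not empty and that $x \neq y$.
	We write $x = \lim_\omega x_n$ and $y = \lim_\omega y_n$.
	Choose $\delta \in (0,|x-y|]$ such that $x$ and $y$ are at distance more than $3\delta$ from $Z$, and put $\epsilon = \delta/(16k)$.
	Let $(z^i)_{i \geq 1}$ be a dense sequence in $Z$, with $z^i = \lim_\omega z^i_n$.

	\paragraph{}
	We apply Theorem~\ref{res: detours} to $x_n$ and $y_n$ with the parameters $\ell_n = \lceil \delta d_n\rceil$ and $r_n = \lceil \epsilon d_n\rceil$.
	Put $D_n = \ell_n + |x_n-y_n|$ and
	\[
		\pi_n = 60k^2\, \frac{D_n}{r_n} \left(\frac{V(4kr_n)}{V(\ell_n)}\right)^{1/2k}.
	\]
	The ratio $D_n/r_n$ has a finite $\omega$-limit.
	Moreover $\ell_n \geq 8kr_n$ $\omega$-almost surely.
	Thus $\lim_\omega \pi_n = 0$ by Theorem~\ref{res: doubling}.

	\paragraph{}
	Let $J_n$ be the set of indices $i \leq 1/(2\pi_n)$ such that $z^i_n$ is at distance more than $\ell_n+r_n$ from both $x_n$ and $y_n$.
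	Each fixed index belongs to $J_n$ $\omega$-almost surely.
	The random path from $x_n$ to $y_n$ meets one of the balls $B(z^i_n,r_n)$, $i \in J_n$, with probability at most $1/2$.
	Hence there is a path $\eta_n$ from $x_n$ to $y_n$, of length at most $30k^2D_n$, which avoids all of them.
	We parametrize it proportionally to time on $[0,1]$.
	The ultralimit of these paths joins $x$ to $y$ and has length at most
	\[
		30k^2\left(\delta + |x-y|\right) \leq 60k^2|x-y|.
	\]
	It stays at distance at least $\epsilon$ from every $z^i$, and therefore from $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{res: main - cones}]
	Let $x$ and $y$ be distinct points of $X_\omega$, and put $a = |x-y|$.
	By Lemma~\ref{res: empty interior}, for every $i \geq 1$ there are $x^i,y^i \in X_\omega \setminus Z$ such that $|x^i-x| \leq 2^{-i}a$ and $|y^i-y| \leq 2^{-i}a$.
	Using Proposition~\ref{res: avoid separable} we join in $X_\omega \setminus Z$ the consecutive terms of the sequence
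	\[
		\dots, x^3, x^2, x^1, y^1, y^2, y^3, \dots
	\]
	The distances between consecutive terms add up to at most $2a + 3a$.
	So the concatenation of these paths has length at most $300k^2a$.
	It extends to a path from $x$ to $y$ which meets $Z$ at most at its endpoints.
\end{proof}

\begin{coro}
	Let $U$ be a connected open subset of $X_\omega$ and $Z$ a closed separable subset of $X_\omega$.
	Then $U \setminus Z$ is path-connected.
	In particular $X_\omega$ has no local cut point.
	Moreover every finite simple graph embeds topologically in $X_\omega$.
\end{coro}

\begin{proof}
	Let $x,y \in U \setminus Z$.
	Since $X_\omega$ is geodesic, $x$ and $y$ are joined by a path in $U$.
	Choose $\delta>0$ such that $U$ contains the closed $2\delta$-neighborhood of this path.
	By Lemma~\ref{res: empty interior} there is a finite sequence of points outside $Z$, starting at $x$ and ending at $y$, which lie within distance $\delta$ of the path and whose consecutive terms are at distance at most $\delta/(60k^2)$.
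	Proposition~\ref{res: avoid separable} connects these consecutive terms by paths of length at most $\delta$ avoiding $Z$.
	All of them lie in $U$.

	To embed a finite graph, we map its vertices to distinct points and add the edges one at a time.
	At each step we apply Theorem~\ref{res: main - cones} to the compact set formed by the vertices and the edges already drawn.
	The resulting path contains an embedded arc with the same endpoints, which we take for the new edge.
\end{proof}

\end{document}
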